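\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{pf}{\noindent \textbf{Proof.}}{\qed\vspace{.5\baselineskip}}

\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}^{2}}
\def\d{\partial}
\def\St{{\tilde S}}
\def\Mt{{\tilde M}}
\def\ft{{\tilde f}}

\begin{document}

\title{Virtually Semiconjugate Surface Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a pseudo-Anosov map of a closed surface, and any mapping class of any closed surface, we prove that each sufficiently high power of the first lifts to a finite cover on which it is semiconjugate to the second, by a map of non-zero degree. There are applications to fibered hyperbolic $3$-manifolds and to automorphisms of finitely generated groups.

Subject code: 57K20, 57M10, 37E30
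\end{abstract}

\maketitle

\section{Introduction}

Let $f:S\rightarrow S$ and $h:\Sigma\rightarrow\Sigma$ be orientation preserving homeomorphisms of closed, connected, oriented surfaces. A \emph{semiconjugacy} from $f$ to $h$ is a map $q:S\rightarrow\Sigma$ for which $qf$ is homotopic to $hq$. We say that $f$ \emph{dominates} $h$ if there is a semiconjugacy of non-zero degree. We say that $f$ \emph{virtually dominates} $h$ if some lift of $f$ to a connected, unbranched, finite cover of $S$ dominates $h$.

The problem we consider is how much of the behaviour of other mapping classes can be found among the lifts of a single pseudo-Anosov map and its powers. McMullen \cite{McMullen} conjectured that some lift always has a homological eigenvalue off the unit circle. This was proved by Hadari \cite{Hadari} for surfaces with boundary, and by Liu \cite{Liu} in general. In dimension three, Sun \cite{Sun} and Liu and Sun \cite{LS} proved that a closed hyperbolic manifold has finite covers mapping with non-zero degree onto any closed oriented manifold, but their constructions give no control over fibrations. Agol \cite{AgolICM} asked whether any two hyperbolic $3$-manifolds have fibered finite covers related by a fiber preserving map of non-zero degree. In his question the fibrations may be chosen freely.

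The corresponding problem with a prescribed map is familiar in arithmetic geometry, where the part of $f$ is played by the Frobenius. Bogomolov and Tschinkel \cite{BT} conjecture that every curve of genus at least two over $\overline{\mathbb{F}}_{p}$ has \'etale covers mapping onto every other curve, and they prove this for hyperelliptic curves when $p\geqslant 5$. Our main result is the topological analogue of their conjecture:

\begin{thm} \label{main}
Suppose $f$ is pseudo-Anosov, and $h$ is arbitrary. Then $f^{k}$ virtually dominates $h$ for all sufficiently large $k$. The semiconjugacy may be chosen to be $\pi_{1}$-surjective.
\end{thm}

No relation between the genera of $S$ and $\Sigma$ is assumed. Passing to a power is necessary, as we explain in Section \ref{remarks}.

For the proof, we immerse several copies of $\Sigma$, each with two discs removed, in $S$. We deform these immersions by adding surfaces along one set of boundary curves and discarding surfaces along the other. The dynamics of $f$ on the circle at infinity give enough room to return to the original immersions, with their markings changed by $h$. Subgroup separability then provides the finite cover.

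The strategy of using surfaces of large genus in place of discs, and then appealing to separability, is due to Sun \cite{Sun}. He also uses two copies of a construction to cancel an obstruction. Our surfaces must lie in the fiber, so they cannot come from his good pants construction, and we take them from a theorem of Calegari \cite{Calegari}. In effect we build an endperiodic map inside a pseudo-Anosov one, a situation studied in \cite{CLR,LMT}.

We give two applications. The first answers Agol's question for closed manifolds, with both fibrations specified in advance.

\begin{cor} \label{bundles}
Let $M$ and $N$ be closed, connected, oriented surface bundles over the circle, with $M$ hyperbolic. Then there is a finite cover $\Mt$ of $M$, and a map $\Mt\rightarrow N$ of non-zero degree, which sends each fiber of the lifted fibration onto a fiber of $N$.
\end{cor}

\begin{cor} \label{groups}
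Suppose $f$ is pseudo-Anosov, and $\alpha$ is an automorphism of a finitely generated group $G$. For all sufficiently large $k$, there is an automorphism $\phi$ of $\pi_{1}S$ representing $f^{k}$, a $\phi$-invariant subgroup $\Pi'$ of finite index, and a surjection $\rho:\Pi'\rightarrow G$ with $\rho\phi=\alpha\rho$.
\end{cor}

\section{General Discussion.}

All surfaces are oriented, and all homeomorphisms, embeddings and immersions between surfaces preserve orientation. Fix a hyperbolic metric on $S$, so that $\Pi=\pi_{1}S$ acts on $\HH$ and on its boundary circle $S^{1}$.

Theorem \ref{main} is trivial if $\Sigma$ is a sphere, so assume that $\Sigma$ has positive genus. Isotope $h$ to be the identity on a disc $D$. Choose two points in the interior of $D$, a black point $b$ and a white point $w$.

\subsection{A Reduction.}

The finite cover will come from the following result:

\begin{thm}{\cite[Theorem 9.2]{Agol}} \label{lerf}
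Let $M$ be a closed hyperbolic $3$-manifold, $H$ a finitely generated subgroup of $\pi_{1}M$, and $F$ a finite subset of $\pi_{1}M-H$. Then some finite index subgroup of $\pi_{1}M$ contains $H$ and is disjoint from $F$.
\end{thm}

Call a compact surface $P$ \emph{bordered} if each component has non-empty boundary and negative Euler characteristic. Call a map $\iota:P\rightarrow S$ from a bordered surface \emph{convex} if it is homotopic to an immersion with geodesic boundary. When the map is understood we call $P$ convex.

Such an immersion is $\pi_{1}$-injective, and identifies each component of $P$ with the convex core of the corresponding cover of $S$. So $\iota$ is convex exactly when it is $\pi_{1}$-injective on each component, and its lift to the corresponding cover is homotopic to an embedding. This has two consequences:

\begin{list}{(\roman{enumi})}{\usecounter{enumi}}
\item If $\iota$ is convex, so is $f^{k}\iota$ for every $k\in\Z$.
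\item If a bordered surface is made by gluing bordered surfaces along boundary circles, then a map from it to $S$ is convex if and only if it is convex on each piece.
\end{list}

For (ii), if the whole surface is convex, make the gluing circles geodesic. Conversely, homotope the gluing circles to geodesics, and then straighten each piece relative to them. The orientations put adjacent pieces on opposite sides of each geodesic, so the result is an immersion.

\begin{defn}
A \emph{\textbf{state}} $X=(P,\iota,q)$ consists of a bordered surface $P$ whose boundary circles are divided into two sets $\d_{b}P$ and $\d_{w}P$, a convex map $\iota:P\rightarrow S$, and a map $q:P\rightarrow\Sigma$ which sends $\d_{b}P$ to $b$ and $\d_{w}P$ to $w$. States are considered up to homeomorphism, homotopy of $\iota$, and homotopy of $q$ rel boundary.
\end{defn}

Write $fX=(P,f\iota,q)$ and $hX=(P,\iota,hq)$, and write $nX$ for $n$ disjoint copies of $X$.

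\begin{defn}
A \emph{\textbf{move}} from $(P,\iota,q)$ to $(P',\iota',q')$ is a connected state $(C,\iota_{C},q_{C})$, with two decompositions $C=P\cup E=E'\cup P'$ into bordered surfaces, such that:
\begin{list}{\emph{\arabic{enumi}.}}{\usecounter{enumi}}
\item $P\cap E=\d_{w}P$ and $\d_{b}P=\d_{b}C$, while $E'\cap P'=\d_{b}P'$ and $\d_{w}P'=\d_{w}C$.
\item The restrictions of $\iota_{C}$ to $P$ and $P'$ are homotopic to $\iota$ and $\iota'$.
\item The map $q_{C}$ is homotopic rel boundary to the extension of $q$ which sends $E$ to $w$, and also to the extension of $q'$ which sends $E'$ to $b$.
\end{list}
\end{defn}

Applying a power of $f$ or of $h$ to a move gives another move. Moves can also be composed. Suppose $C_{1}=E_{1}'\cup P'$ ends at $(P',\iota',q')$, and $C_{2}=P'\cup E_{2}$ starts there. Form $E_{1}'\cup P'\cup E_{2}$, which is convex by (ii), and extend $q'$ by $b$ on $E_{1}'$ and by $w$ on $E_{2}$. This is a move, because the homotopies in condition 3 for $C_{1}$ and $C_{2}$ extend by constant maps.

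\begin{lem} \label{closing}
Let $X=(P,\iota,q)$ be a state, and let $k\geqslant 1$. If there is a move from $f^{k}X$ to $h^{-1}X$, then a lift of $f^{k}$ to a connected finite cover is semiconjugate to $h$, by a map with the same degree as $q$. This map is $\pi_{1}$-surjective if $q$ is $\pi_{1}$-surjective on some component of $P$.
\end{lem}

\begin{pf}
Let $C$ be the move, and let $j,j':P\rightarrow C$ be the embeddings of its initial and final states. Then $\iota_{C}j\simeq f^{k}\iota_{C}j'$. Let
\[ M_{k}=S\times[0,1]/(x,1)\sim(f^{k}(x),0), \]
which is hyperbolic by Thurston's theorem. Form a connected finite complex $Z$ by attaching $P\times[0,1]$ to $C$, using $j'$ on $P\times\{0\}$ and $j$ on $P\times\{1\}$. The map $\iota_{C}$ extends to a map $Z\rightarrow M_{k}$ preserving the second coordinate. Let $H$ be the image of $\pi_{1}Z$. It is finitely generated, and it maps onto $\pi_{1}M_{k}/\Pi=\Z$.

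The infinite cyclic cover of $Z$ is a chain of copies $C_{i}$ of $C$, joined by copies of $P\times[0,1]$. Its map to $S\times\mathbb{R}\simeq S$ restricts to $f^{-ik}\iota_{C}$ on $C_{i}$. The part of the chain from $C_{-r}$ to $C_{r}$ is therefore homotopy equivalent, compatibly with the maps to $S$, to the composite $L_{r}$ of the moves $f^{-ik}h^{-i}C$ for $|i|\leqslant r$. So $H\cap\Pi$ is the increasing union of the groups $\pi_{1}L_{r}$.

Make $\iota_{C}$ an immersion with geodesic boundary. By (ii), $C$ then embeds in the convex core of $\HH/\pi_{1}L_{r}$ for every $r$. Choose a compact set $K$ in the universal cover of $C$, regarded as a subset of $\HH$, which projects onto $C$. The finite set
\[ F=\{g\in\Pi-\pi_{1}C \mid gK\cap K\neq\emptyset\} \]
misses each $\pi_{1}L_{r}$, and so misses $H$. Theorem \ref{lerf} gives a finite cover $\Mt$ of $M_{k}$ whose group contains $H$ and misses $F$. As $H$ maps onto $\Z$, this is the mapping torus of a lift $\ft$ of $f^{k}$ to a connected cover $\St$. By the choice of $F$, the surface $C$ embeds in $\St$.

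The map from $Z$ lifts to $\Mt$, so $\ft j'$ and $j$ are homotopic as maps $P\rightarrow\St$. They are $\pi_{1}$-injective embeddings, and no two boundary curves of $j(P)$ are parallel, so they are ambient isotopic. Isotope $\ft$ so that $\ft j'=j$.

Collapse $D$ to a point $*$. This is a homotopy equivalence compatible with $h$, so we keep the same notation for the quotient. Define $\tilde q:\St\rightarrow\Sigma$ to be $qj^{-1}$ on $j(P)$, and $*$ elsewhere. Then $h^{-1}\tilde q\ft$ is $h^{-1}q(j')^{-1}$ on $j'(P)$, and $*$ elsewhere. By condition 3, both maps are homotopic to the extension of $q_{C}$ by $*$. Hence $\tilde q\ft\simeq h\tilde q$. The statements about degree and surjectivity are clear from the definition of $\tilde q$.
\end{pf}

It remains to find such a move. For this we need a supply of convex surfaces.

\subsection{Constructing Convex Surfaces.}

We first find convex surfaces with prescribed boundary, using the following results:

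\begin{thm}{\cite{Scott}} \label{scott}
A compact subset of a cover of $S$ with finitely generated fundamental group embeds in some intermediate finite cover of $S$.
\end{thm}

\begin{thm}{\cite[Theorem C]{Calegari}} \label{calegari}
Let $\delta_{1},\ldots,\delta_{r}$ be primitive oriented closed geodesics in $S$ with distinct images, and let $m_{i}$ be positive integers with $\sum m_{i}[\delta_{i}]=0$ in $H_{1}(S;\Z)$. For some $d\geqslant 1$, there is an immersed compact surface in $S$ whose boundary circles positively cover the $\delta_{i}$, with total degree $dm_{i}$ over $\delta_{i}$.
\end{thm}

We write finite collections of oriented essential closed curves in $S$ additively, allowing repetitions, and regard the curves up to free homotopy. A bar denotes reversal of orientation.

\begin{lem} \label{bounding}
Let $c$ be a non-empty collection whose total homology class is zero. There is an integer $n_{0}\geqslant 1$ such that $nc$ is the oriented boundary of a connected convex surface, for every positive multiple $n$ of $n_{0}$.
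\end{lem}

\begin{pf}
We begin by finding a connected convex surface $W_{c}$ with boundary $c+\bar c$, for an arbitrary non-empty collection $c$.

By Theorem \ref{scott}, each curve $c_{i}$ of $c$ lifts to a simple curve in some finite cover. After passing to a double cover if necessary, the lift is non-separating, so it lies in a convex one-holed torus $T_{i}$. Choose a half-plane $K_{i}\subset\HH$ which embeds in the funnel of $\HH/\pi_{1}T_{i}$. Translating by elements of $\Pi$, we may assume that the half-planes complementary to the $K_{i}$ have disjoint closures in $\HH\cup S^{1}$. Delete the interior of $K_{i}$ from $\HH/\pi_{1}T_{i}$, and glue what is left to the corresponding side of $\bigcap K_{i}$. The result is a complete surface, and hence a cover of $S$, which contains the $T_{i}$ disjointly. By Theorem \ref{scott} the $T_{i}$ embed disjointly in a finite cover. Cut this cover along the $c_{i}$ to obtain $W_{c}$.

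Write $c\rightarrow c'$ if $c+\bar c'$ bounds a convex surface, which may be disconnected or empty. This relation is reflexive and additive. It is also transitive, as we can glue and discard any closed components. For a single curve $\delta$, the surface $W_{\delta}$ shows that $\delta+\bar\delta\rightarrow 0$.

The surface $W_{\delta}$ has positive genus, and its fundamental group is free on the handle generators and either one of its boundary curves. Send one pair of handle generators to the permutations $(1\ 2\ \cdots\ a)$ and $(1\ \ a+1)\cdots(a\ \ 2a)$, and the remaining generators to the identity. The other boundary curve is sent to a product of two disjoint $a$-cycles. The resulting covers of $W_{\delta}$ show that
\[ 2\delta^{a}\rightarrow 2a\,\delta \qquad\text{and}\qquad 2a\,\delta\rightarrow 2\delta^{a}. \]

Now suppose $c$ is null-homologous. These relations give $2c\rightarrow\sum m_{i}\delta_{i}$, where the sum is either empty or as in Theorem \ref{calegari}. Let $T$ be the surface given by that theorem, with closed components removed. If the sum is empty, take $T$ empty and $d=1$. Then
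\[ 4dc\rightarrow 2d\sum m_{i}\delta_{i}\rightarrow 2\,\d T\rightarrow 0. \]
So $nc$ bounds a convex surface whenever $4d$ divides $n$. Gluing this surface to $W_{nc}$ makes it connected.
\end{pf}

Our other source of convex surfaces is the classical ping-pong construction. A \emph{ribbon graph} $\Gamma$ is a finite graph, with all valences at least three, together with a cyclic order on the oriented edges leaving each vertex. It thickens to a bordered surface $N(\Gamma)$.

\begin{defn}
A \emph{\textbf{diagram}} on $\Gamma$ assigns a closed arc $I_{e}\subset S^{1}$ and an element $g_{e}\in\Pi$ to each oriented edge $e$, such that:
\begin{list}{\emph{\arabic{enumi}.}}{\usecounter{enumi}}
\item The arcs of the edges leaving any one vertex are disjoint, and occur anticlockwise in the given cyclic order.
\item $g_{\bar e}=g_{e}^{-1}$, and $g_{e}(S^{1}-I_{\bar e})\subset I_{e}$.
\end{list}
The open arcs between consecutive $I_{e}$ at a vertex are called \emph{\textbf{gaps}}. There is one gap for each corner of $\Gamma$.
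\end{defn}

The elements $g_{e}$ determine a homotopy class of maps $N(\Gamma)\rightarrow S$.

\begin{lem} \label{pingpong}
The map determined by a diagram is convex.
\end{lem}

\begin{pf}
For one orientation $e$ of each edge, shrink $I_{e}$ to the closure of $g_{e}(S^{1}-I_{\bar e})$. For each vertex take a copy of $\HH$, and remove the open half-planes facing its arcs. Glue the sides of these regions in pairs using the $g_{e}$. Distinct sides of a region are a positive distance apart, so we obtain a complete surface locally isometric to $S$. It is therefore a covering space of $S$, and by construction it is the interior of $N(\Gamma)$.
\end{pf}

We shall use three operations on diagrams.

To \emph{change coordinates}, choose $a_{v}\in\Pi$ for each vertex $v$. For an edge $e$ from $v$ to $v'$, replace $(I_{e},g_{e})$ by $(a_{v}^{-1}I_{e},a_{v}^{-1}g_{e}a_{v'})$. This does not alter the homotopy class of the map to $S$.

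To \emph{split} a vertex, choose points in two non-consecutive gaps, which divide $S^{1}$ into closed arcs $J$ and $J'$. Replace the vertex by two vertices $v$ and $v'$, carrying the edges whose arcs lie in $J$ and $J'$ respectively. Join $v$ to $v'$ by a new edge $e$, with $I_{e}=J'$, $I_{\bar e}=J$ and $g_{e}=1$. This alters neither the thickened surface nor its map to $S$.

Finally, a lift $\tau$ of $f^{r}$ to $\HH$ acts on $S^{1}$, and carries $(I_{e},g_{e})$ to a diagram $(\tau I_{e},\tau g_{e}\tau^{-1})$. This composes the map to $S$ with $f^{r}$.

\subsection{Proof of Theorem \ref{main}.}

We first break $h$ up into elementary steps. A \emph{quadrangulation} $Q$ is a cell decomposition of $\Sigma$ with vertices $b$ and $w$, in which every edge joins $b$ to $w$ and every face is a square. We consider $Q$ up to isotopy fixing $b$ and $w$. Each square has a black diagonal and a white diagonal, joining its two corners of that colour. The white diagonals form a one-vertex spine of $\Sigma-b$, and this spine determines $Q$.

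The squares on the two sides of an edge are distinct, since otherwise a white diagonal would bound a monogon. Deleting the edge therefore leaves a hexagon. Number its corners $0,\ldots,5$ anticlockwise, so that the even corners are black and the deleted edge joins $0$ to $3$. To \emph{turn} the edge is to replace it by the diagonal joining $2$ to $5$. Three successive turns restore the original edge. One turn, or two turns, slide one of the two white diagonals in the hexagon along the other, and every slide of one edge of the spine along an adjacent edge arises in this way.

The next result is stated by Bene in terms of linear chord diagrams, which become one-vertex spines when their cores are collapsed.

\begin{thm}{\cite[Section 5]{Bene}} \label{bene}
Any two one-vertex spines of a once-punctured surface of positive genus are related by isotopy and finitely many slides.
\end{thm}

\begin{lem} \label{turns}
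If $g$ is a homeomorphism of $\Sigma$ fixing $b$ and $w$, then $g(Q)$ can be obtained from $Q$ by a sequence of turns.
\end{lem}

\begin{pf}
Turns can be undone, so the mapping classes of $(\Sigma,b,w)$ for which this holds form a subgroup $\Phi$. By Theorem \ref{bene}, $\Phi$ maps onto the mapping class group of $(\Sigma,b)$. The kernel of the forgetful map is generated by pushing $w$ around the white diagonals \cite[Theorem 4.6]{FM}, so it is enough to show that these pushes lie in $\Phi$.

Choose a square, with black diagonal $\beta$. Cutting $\Sigma$ along all the other black diagonals gives an annulus. Its core is the white diagonal of the square, and $\beta$ is a spanning arc. Turns also realize all slides of black diagonals, so we may slide one end of $\beta$ once around a boundary component of the annulus. The effect on $Q$ is that of a Dehn twist parallel to that component. So $\Phi$ contains the twists about the curves on either side of the white diagonal. The push is the product of one of these twists with the inverse of the other.
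\end{pf}

Next we recall some standard facts about $f$, for which see \cite{CB,FLP}. Lift the stable and unstable foliations to $\HH$. Each non-singular leaf has two endpoints in $S^{1}$, which vary continuously among non-singular leaves. Distinct non-singular leaves have no common endpoint. A stable and an unstable leaf cross at most once, and they cross if and only if their endpoints are linked.

Let $x\in\HH$ lie over a non-singular periodic point, and let $t$ be a lift of a power $f^{p}$, $p\geqslant 1$, which fixes $x$ and each of the four half-leaves at $x$. The unstable leaf $u$ and the stable leaf $s$ through $x$ are non-singular. Orient them so that $u$ points to the right and $s$ points up, and call a crossing of this sign \emph{positive}. Write $u^{+},s^{+}$ for their forward endpoints, and $u^{-},s^{-}$ for their backward endpoints. On each of the two arcs of $S^{1}-\{s^{+},s^{-}\}$, the positive powers of $t$ converge, uniformly on compact sets, to the endpoint of $u$ in that arc.

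\begin{lem} \label{staircase}
There is an element $\gamma\in\Pi$, and integers $l\leqslant 0<m$, such that the oriented leaves $s_{i}=\gamma^{i}s$ and $u_{j}=\gamma^{j}u$ have the following properties. The leaf $s_{i+1}$ lies to the right of $s_{i}$, and $u_{j+1}$ lies above $u_{j}$. The leaves $s_{i}$ and $u_{j}$ cross positively if $l\leqslant j-i\leqslant m$, and are disjoint if $j-i$ is $l-1$ or $m+1$.
\end{lem}

\begin{pf}
If the foliations of $S$ are not orientable, pass to the branched double cover which orients them. Every infinite half-leaf is dense, so the upward stable half-leaf from the periodic point meets the leftward unstable half-leaf from the same point. Project the resulting loop to $S$ and lift it to $\HH$. We obtain $\gamma\in\Pi$ such that the upper half of $s$ crosses the left half of $\gamma u$ positively.

So $s$ crosses $u$ and then $\gamma u$, and $\gamma u$ crosses $s$ and then $\gamma s$, and all these crossings are positive. It follows that $\gamma$ maps the closed arc of $S^{1}$ above $u$ into its own interior, and does the same to the closed arc to the right of $s$. In particular $\gamma$ fixes neither endpoint of $s$. The leaves $u_{j}$ converge to the fixed points of $\gamma$ as $j\rightarrow\pm\infty$, so only finitely many of them cross $s$. Let $[l,m]$ be the maximal interval of integers containing $0$ and $1$ for which they do. These crossings are all positive, because the arcs above the $u_{j}$ are nested. Translating by $\gamma^{i}$ gives the lemma.
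\end{pf}

Let $P_{0}$ be the surface obtained from $\Sigma$ by blowing up $b$ and $w$ to boundary circles, and let $q_{0}:P_{0}\rightarrow\Sigma$ collapse these circles again. The graph $\Gamma_{Q}$ dual to a quadrangulation $Q$ is a $4$-valent ribbon graph which thickens to $P_{0}$. Its corners correspond to the corners of the squares, and so are coloured alternately black and white. By Lemma \ref{pingpong}, a diagram on two disjoint copies of $\Gamma_{Q}$ defines a state, in which the map to $\Sigma$ is $q_{0}$ on each copy of $P_{0}$.

\begin{defn}
A state is \emph{\textbf{outgoing}} for $Q$ if it is defined by a diagram on two copies of $\Gamma_{Q}$ such that:
\begin{list}{\emph{\arabic{enumi}.}}{\usecounter{enumi}}
\item At every vertex, $s^{+}$ lies in one white gap and $s^{-}$ in the other.
\item The two copies of each vertex of $\Gamma_{Q}$ have $s^{+}$ in opposite corners.
\item If $e^{1}$ and $e^{2}$ are the two copies of an oriented edge, then $[g_{e^{1}}]+[g_{e^{2}}]=0$ in $H_{1}(S;\Z)$.
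\end{list}
It is \emph{\textbf{incoming}} for $Q$ if the same holds with $u$ in place of $s$, and black in place of white.
\end{defn}

If $X$ is incoming for $Q$, then $h^{-1}X$ is incoming for $h^{-1}(Q)$, since we may transport the diagram by $h^{-1}$.

\begin{lem} \label{onestep}
If $Q'$ is obtained from $Q$ by a turn, then there is a state which is incoming for $Q$ and outgoing for $Q'$.
\end{lem}

\begin{pf}
Delete the edge being turned, and let $\Gamma$ be the dual graph of what remains. It has one vertex for the hexagon, and one for each of the other squares. Number the corners of each of these squares $0,\ldots,3$ anticlockwise, with $0$ black.

By Lemma \ref{staircase}, the points in each row of the following table occur anticlockwise on $S^{1}$. In the first row, $s_{0}$ misses $u_{m+1}$ and the other three pairs of a stable and an unstable leaf cross. In the second row, $s_{1}$ misses $u_{l}$ and the other three pairs cross. Each of the last two rows comes from a single crossing.

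\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|cccccc}
Corner & $0$ & $1$ & $2$ & $3$ & $4$ & $5$ \\ \hline
Hexagon, first copy & $u_{m}^{+},\,u_{m+1}^{+}$ & $s_{1}^{+}$ & $u_{m+1}^{-}$ & $s_{0}^{+}$ & $u_{m}^{-}$ & $s_{0}^{-},\,s_{1}^{-}$ \\
Hexagon, second copy & $u_{l+1}^{-},\,u_{l}^{-}$ & $s_{0}^{-}$ & $u_{l}^{+}$ & $s_{1}^{-}$ & $u_{l+1}^{+}$ & $s_{1}^{+},\,s_{0}^{+}$ \\
Square, first copy & $u_{m+1}^{+}$ & $s_{1}^{+}$ & $u_{m+1}^{-}$ & $s_{1}^{-}$ & & \\
Square, second copy & $u_{l}^{-}$ & $s_{0}^{-}$ & $u_{l}^{+}$ & $s_{0}^{+}$ & &
\end{tabular}
\end{center}

At each vertex of two copies of $\Gamma$, choose arcs $I_{e}$ so that the gaps contain the points shown. The commutator subgroup of $\Pi$ is a non-trivial normal subgroup, so the pairs of fixed points of its elements are dense in $S^{1}\times S^{1}$. For one orientation $e$ of each edge, let $g_{e}$ be a high power of an element of $[\Pi,\Pi]$ with repelling point inside $I_{\bar e}$ and attracting point inside $I_{e}$. This gives a diagram, and so a state $X$.

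Split each copy of the hexagon vertex, using a point between the two entries in gap $0$ and any point in gap $3$. We get a diagram for $X$ on two copies of $\Gamma_{Q}$, in which all the $g_{e}$ are null-homologous. At each vertex the two black gaps are joined by a leaf from the table. For the two copies of the square $0123$ these leaves are $u_{m+1}$ and $u_{l}$. For $3450$ they are $u_{m}$ and $u_{l+1}$, and for the remaining squares they are $u_{m+1}$ and $u_{l}$. In every case the two leaves point to opposite corners, and their subscripts add up to $l+m+1$.

At a vertex whose leaf is $u_{j}$, change coordinates by $\gamma^{j}$. Conditions 1 and 2 for an incoming state now hold. The sum $[g_{e^{1}}]+[g_{e^{2}}]$ loses $(l+m+1)[\gamma]$ at the start of $e$ and gains the same amount at the end, so it is still zero. Thus $X$ is incoming for $Q$.

Now return to the original diagram, and split using a point between the two entries in gap $5$ and any point in gap $2$. This gives a diagram for $X$ on two copies of $\Gamma_{Q'}$. The white gaps in the two copies of $2345$ are joined by $s_{0}$ and $s_{1}$. In $5012$, and in the remaining squares, they are joined by $s_{1}$ and $s_{0}$. In every case the leaves point to opposite corners, and their subscripts add up to $1$. Changing coordinates as before shows that $X$ is outgoing for $Q'$.
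\end{pf}

The states associated to consecutive turns can be joined by moves:

\begin{lem} \label{move}
Suppose $X$ is outgoing for $Q$, and $X'$ is incoming for $Q$. For each sufficiently large $k$ there is an integer $n_{0}\geqslant 1$, such that there is a move from $nf^{k}X$ to $nX'$ for every positive multiple $n$ of $n_{0}$.
\end{lem}

\begin{pf}
First observe that $f^{r}X$ is outgoing for $Q$, for any $r$. Stable leaves are dense in $S$, so there are lifts $\tau$ of $f^{r}$ for which the endpoints of $\tau^{-1}s$ are arbitrarily close to those of $s$, in one order or the other. Gaps are open, so applying such a $\tau$ to the diagram preserves all three conditions. Taking $r=0,\ldots,p-1$, we see that we need only consider multiples $k$ of $p$.

Call the vertices and edges in the diagram for $X$ \emph{old}, and those in the diagram for $X'$ \emph{new}. At an old vertex, mark the black corner lying to the right of $s$. At a new vertex, mark the black corner containing $u^{+}$. By condition 2, the two old copies of a vertex of $\Gamma_{Q}$ have different marked corners, and so do the two new copies. Identify each old copy with the new copy that has the same marked corner. This produces an $8$-valent graph $\Theta$.

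Apply $t^{k/p}$ to the old diagram, so that it defines $f^{k}X$. A black gap of the old diagram, together with its two neighbouring arcs, was a compact arc missing $s^{+}$ and $s^{-}$. So for large $k$, its image lies inside the new gap of the same black corner. The eight arcs at each vertex of $\Theta$ are then disjoint. Suppose the old edges there are $e_{1},\ldots,e_{4}$ in cyclic order, with black corners $(e_{1},e_{2})$ and $(e_{3},e_{4})$, and let $e_{i}'$ be the corresponding new edges. The cyclic order of the arcs is
\[ e_{1}',\ e_{1},\ e_{2},\ e_{2}',\ e_{3}',\ e_{3},\ e_{4},\ e_{4}'. \]
With this ribbon structure we have a diagram on $\Theta$, so $N(\Theta)$ is convex.

The boundary circles of $N(\Theta)$ are of three kinds. There are the black boundary circles of the old graph, and the white boundary circles of the new graph. The remaining circles pass through corners between some $e_{i}$ and $e_{i}'$, and each of them runs back and forth over a single edge $e$ of $\Gamma_{Q}$. Let $c_{e}$ be the collection of those over $e$. Together they traverse each old copy of $e$ once in one direction, and each new copy once in the other. By condition 3, $c_{e}$ is null-homologous in $S$.

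By Lemma \ref{bounding}, for all sufficiently divisible $n$ there are connected convex surfaces $R_{e}$ with boundary $n\bar c_{e}$. Glue these to $n$ copies of $N(\Theta)$, to form a convex surface $C$. Every component of every copy of $N(\Theta)$ meets each $R_{e}$, so $C$ is connected. Let $\d_{b}C$ and $\d_{w}C$ consist of the circles of the first and second kinds.

We now define $q_{C}$. On each copy of $\Theta$, it is the projection to $\Gamma_{Q}\subset\Sigma$. The graph $\Theta$ cuts $N(\Theta)$ into annuli, and $\Gamma_{Q}$ cuts $\Sigma$ into a black polygon centred at $b$ and a white polygon centred at $w$. Each annulus meeting $\d_{b}C$ or $\d_{w}C$ runs once around the corresponding polygon, and we map it radially onto that polygon. The annuli meeting $R_{e}$ are attached along copies of $e$. As $e$ is an arc, we may extend $q_{C}$ over these annuli and over $R_{e}$, with image in $e$.

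Cut $C$ along the old graph. This leaves the black annuli and a surface $E_{0}$, which is made from the white annuli, the new edges, and the $R_{e}$ with their adjacent annuli. Each edge of $\Gamma_{Q}$ occurs exactly once as a side of the white polygon, and the new edges leave each vertex within the white corners of the old graph. So the restriction of $q_{C}$ to $E_{0}$ lifts to the closed white polygon, before its sides are identified. The polygon is contractible. Hence this restriction is homotopic, rel boundary, to the map which is radial on a collar of the old graph and equal to $w$ elsewhere.

This collar and the black annuli together form the state $nf^{k}X$. Let $E$ be the closure of its complement. Every component of $E$ contains some $R_{e}$, so $E$ is bordered. This gives the first decomposition required of a move. Cutting along the new graph, and using the black polygon, gives the second decomposition, with final state $nX'$.
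\end{pf}

We are ready to assemble the moves. By Lemma \ref{turns}, there are quadrangulations $Q_{0},Q_{1},\ldots,Q_{r}=h^{-1}(Q_{0})$, each obtained from the previous one by a turn. We may assume that $r\geqslant 1$, by turning an edge three times if necessary. For $1\leqslant i\leqslant r$, Lemma \ref{onestep} gives a state $X_{i}$ which is incoming for $Q_{i-1}$ and outgoing for $Q_{i}$. Put $X_{r+1}=h^{-1}X_{1}$, which is incoming for $Q_{r}$.

Any sufficiently large $k$ can be written as $k_{1}+\cdots+k_{r}$, where $k_{i}$ is large enough for Lemma \ref{move} to apply to $X_{i}$ and $X_{i+1}$. Let $n$ be a common multiple of the resulting integers $n_{0}$. For each $i$ we then have a move from $nf^{k_{i}}X_{i}$ to $nX_{i+1}$. Apply $f^{k_{i+1}+\cdots+k_{r}}$ to the $i$th move, and compose. The result is a move from $f^{k}(nX_{1})$ to $h^{-1}(nX_{1})$.

The state $nX_{1}$ consists of $2n$ copies of $P_{0}$, each mapped to $\Sigma$ by the $\pi_{1}$-surjective degree one map $q_{0}$. By Lemma \ref{closing}, a lift of $f^{k}$ is semiconjugate to $h$ by a $\pi_{1}$-surjective map of degree $2n$. Theorem \ref{main} follows.

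\subsection{Remarks on the Hypotheses of Theorem \ref{main}} \label{remarks}

A map of non-zero degree is onto on rational homology. So if $\ft$ dominates $h$, every homological eigenvalue of $h$ is also one of $\ft$. If $f$ has stretch factor $\lambda$, then the homological eigenvalues of a lift of $f^{k}$ have modulus at most $\lambda^{k}$. Therefore no single value of $k$ works for all $h$.

For the same reason, the theorem fails if $f$ has no pseudo-Anosov piece. The homological eigenvalues of all lifts of its powers are then roots of unity.

The argument gives no bound on the degree $2n$, and we do not know whether degree one can be achieved. Nor does it treat punctured surfaces, for which Theorem \ref{calegari} is false.

\section{Hyperbolic Surface Bundles.}

Let $M$ and $N$ be the mapping tori of $f:S\rightarrow S$ and $h:\Sigma\rightarrow\Sigma$. As $M$ is hyperbolic, we may take $f$ to be pseudo-Anosov. Theorem \ref{main} gives a lift $\ft:\St\rightarrow\St$ of some $f^{k}$, and a semiconjugacy $q$ of non-zero degree from $\ft$ to $h$. The mapping torus $\Mt$ of $\ft$ is a finite cover of $M$, and its fibers are the components of the pre-images of the fibers of $M$.

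Choose a homotopy $q_{y}$, $y\in[0,1]$, from $q$ to $h^{-1}q\ft$. The formula $(x,y)\mapsto(q_{y}(x),y)$ respects the identifications in the two mapping tori, so it defines a map $\Mt\rightarrow N$. This map has the same degree as $q$, and it sends fibers onto fibers. Corollary \ref{bundles} follows.

Every closed hyperbolic $3$-manifold has an oriented finite cover which fibers over the circle \cite[Theorem 9.2]{Agol}. So Agol's question has a positive answer for closed manifolds, starting from any choice of virtual fibrations.

\section{Automorphisms of Finitely Generated Groups.}

Let $\alpha$ be an automorphism of $G$, and let $\mathbf{g}=(g_{1},\ldots,g_{r})$ generate $G$. Both $\mathbf{g}$ and $\alpha\mathbf{g}$ are generating tuples, so there are Nielsen transformations of $2r$-tuples
\[ (\mathbf{g},\mathbf{1})\rightarrow(\mathbf{g},\alpha\mathbf{g})\rightarrow(\mathbf{1},\alpha\mathbf{g})\rightarrow(\alpha\mathbf{g},\mathbf{1}). \]
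Let $\sigma:F_{2r}\rightarrow G$ be the surjection from the free group defined by $(\mathbf{g},\mathbf{1})$. These transformations give an automorphism $\beta$ of $F_{2r}$ with $\sigma\beta=\alpha\sigma$.

Realize $\beta$ by an orientation preserving homeomorphism of a handlebody, and let $h$ be its restriction to the boundary $\Sigma$. For large $k$, let $\ft$ and $q:\St\rightarrow\Sigma$ be given by Theorem \ref{main}. Put $\Pi'=\pi_{1}\St$, and let $\rho$ be the composition of the surjections
\[ \Pi'\rightarrow\pi_{1}\Sigma\rightarrow F_{2r}\rightarrow G. \]

A lift of $\ft$ to $\HH$ induces an automorphism $\phi$ of $\pi_{1}S$, which represents $f^{k}$ and preserves $\Pi'$. The maps $\rho\phi$ and $\alpha\rho$ differ by an inner automorphism of $G$. As $\rho$ is onto, we can remove this difference by changing the lift by an element of $\Pi'$. Corollary \ref{groups} follows.

\end{document}
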